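\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{thmintro}{Theorem}
\renewcommand{\thethmintro}{\Alph{thmintro}}
\newtheorem{corintro}[thmintro]{Corollary}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\newtheorem{quesintro}[thmintro]{Question}
\numberwithin{equation}{section}
\newcommand{\ep}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\cost}{\operatorname{cost}}
\newcommand{\ocap}{\operatorname{cap}}
\newcommand{\mdim}{\operatorname{mdim}}

\title{Random walk entropy and the uniform Rokhlin property}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We establish the uniform Rokhlin property for all free minimal actions of infinite, finitely generated Liouville groups on compact metrizable spaces. No assumption is made on the dimension of the space, or on the growth or the algebraic structure of the group. It follows that such an action has mean dimension zero exactly when it has the small boundary property. The proof uses the sublinear entropy of a random walk to construct low-dimensional factors which are almost free. We then show, for arbitrary amenable groups, that such factors produce Rokhlin towers.
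\end{abstract}

\maketitle

\section{Introduction}

The Ornstein--Weiss theorem provides F{\o}lner towers of almost full measure for every free measure preserving action of an amenable group. Its topological counterpart is Niu's \emph{uniform Rokhlin property} \cite{Niu}, which asks for open towers that are large for all invariant measures at once. This property is the main tool for actions on infinite-dimensional spaces. Combined with comparison, it bounds the radius of comparison of the crossed product by half the mean dimension \cite{Niu}, and it gives sharp embeddings into cubical shifts \cite{Nar, GL}.

Freeness alone does not imply the uniform Rokhlin property, even for $\mathbb Z$ (see \cite{Shi}). The natural additional hypothesis is the marker property, which every free minimal action has.

\begin{quesintro}\label{Q}
Let $G$ be a countably infinite amenable group. Does every free action of $G$ with the marker property, and in particular every free minimal action, have the uniform Rokhlin property?
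\end{quesintro}

An equivalent question is posed in \cite{Nar}. The answer is positive for $\mathbb Z$ by work of Lindenstrauss \cite{Lin}. For $\mathbb Z^d$ it is positive by the Voronoi tilings of Gutman, Lindenstrauss and Tsukamoto \cite{GLT, NiuZd}. Naryshkin extended this to abelian groups and to groups with finite conjugacy classes \cite{Nar}. For an arbitrary amenable group, the small boundary property is a sufficient condition \cite{KS}, but it forces the mean dimension to vanish.

We replace these algebraic hypotheses on $G$ by a probabilistic one. Write $H$ for Shannon entropy, in bits. We call a finitely generated group \emph{Liouville} if it carries a symmetric probability measure $\nu$, with generating support and $H(\nu)<\infty$, such that
\[
\lim_{n\to\infty}\tfrac1n H(\nu^{*n})=0 .
\]
For measures of finite entropy, this is equivalent to triviality of the Poisson boundary \cite{KV}. Liouville groups are amenable.

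\begin{thmintro}\label{B}
Let $G$ be an infinite, finitely generated Liouville group. Then every free action of $G$ on a compact metrizable space with the marker property has the uniform Rokhlin property. In particular, this holds for every free minimal action of $G$.
\end{thmintro}

The theorem applies to groups of subexponential growth, to polycyclic groups, and to the lamplighter groups over $\mathbb Z$ and $\mathbb Z^2$ \cite{KV, Kai}. It also applies to groups generated by bounded automata \cite{AAMV}, and to the infinite simple Liouville groups of Matte Bon \cite{MB}.

We do not answer Question~\ref{Q} in full. Every countable amenable group has a symmetric generating measure with trivial Poisson boundary \cite{KV, Ros}, so for finitely generated groups the only extra hypothesis in Theorem~\ref{B} is that this measure has finite entropy. This is a real restriction: it excludes the lamplighter group over $\mathbb Z^3$ \cite{Ers}.

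Lindenstrauss and Weiss showed that the small boundary property implies mean dimension zero \cite{LW}. The converse for free minimal actions is known for $\mathbb Z$ and $\mathbb Z^d$ \cite{Lin, GLT}, and is open for general amenable groups. Theorem~\ref{B} settles it for Liouville groups.

\begin{corintro}\label{C}
Let $G$ be an infinite, finitely generated Liouville group, and let $G\curvearrowright X$ be a free minimal action on a compact metrizable space.
\begin{enumerate}
\item The mean dimension of the action equals its dynamical dimension in the sense of \cite{Mey}.
\item The action has mean dimension zero if and only if it has the small boundary property. In this case $C(X)\rtimes G$ has uniform property $\Gamma$.
\end{enumerate}
\end{corintro}

We do not prove comparison here, so we make no claim about $\mathcal Z$-stability.

The difficulty in Question~\ref{Q} is the following. A marker generates a factor of small dimension, but this factor can be far from free. Indeed, there are topologically free minimal actions of amenable groups in which some $k\neq e$ fixes a set of positive measure \cite{Jos}. We therefore enlarge the factor, by recording at a sparse set of points a function which distinguishes $x$ from $kx$. We call the resulting data a \emph{signal}. Its \emph{cost} bounds the dimension of the factor, and its \emph{$k$-loops} are the points whose image in the factor is fixed by $k$ (Definition~\ref{df:signal}).

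\begin{thmintro}\label{D}
Let an infinite, finitely generated Liouville group $G$ act on a compact metrizable space with the marker property, and let $k\in G$ have no fixed points. For every $\ep>0$ there is a signal of cost less than $\ep$ whose $k$-loops have measure less than $\ep$ for every invariant probability measure.
\end{thmintro}

Each enlargement makes stabilizers smaller. This produces a chain of subgroups, and we show that a random walk gains one bit of entropy for each layer of the chain that it crosses. Sublinear entropy then forces the enlargements to be sparse, provided that the walk does not keep returning to the same layer. A preliminary enlargement takes care of this proviso.

The remaining step works for every amenable group. It combines the colour reduction method of distributed computing \cite{CV, Linial} with a general position argument.

\begin{thmintro}\label{E}
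Let a countably infinite amenable group $G$ act on a compact metrizable space. If the conclusion of Theorem~\ref{D} holds for every $k\neq e$, then the action has the uniform Rokhlin property.
\end{thmintro}

Section~\ref{S2} introduces signals and their approximate stabilizers. Section~\ref{S3} contains the estimates on random walks. Theorem~\ref{D} is proved in Section~\ref{S4}. In Section~\ref{S5} we prove Theorem~\ref{E}, and deduce Theorem~\ref{B} and Corollary~\ref{C}.

\section{Preliminaries}\label{S2}

Throughout, $G$ is a countably infinite amenable group acting on a compact metrizable space $X$. We write $M_G(X)$ for the set of invariant probability measures, and $\ocap(A)=\sup_{\mu\in M_G(X)}\mu(A)$ for a Borel set $A$.

We use two standard facts. First, invariant measures lift along factor maps. Second, suppose that $\varphi$ is bounded and upper semicontinuous, and let $\ep>0$. Then there is a continuous function $h>\varphi$ with
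\begin{equation}\label{dini}
\sup_\mu\int h\,d\mu\le \sup_\mu\int\varphi\,d\mu+\ep .
\end{equation}
To see this, write $\varphi$ as a decreasing limit of continuous functions and use compactness of $M_G(X)$. In particular, a closed set with $\ocap<\ep$ has an open neighbourhood with $\ocap<\ep$.

\subsection{Markers and castles}

The action has the \emph{marker property} if for every finite set $Q\subseteq G$ there is an open set $U$ such that $GU=X$ and the sets $qU$, for $q\in Q$, are pairwise disjoint. Then $\ocap(U)\le 1/|Q|$. By compactness, there are a closed set $Z\subseteq U$ and a finite set $L\subseteq G$ such that $Lx$ meets $Z$ for every $x\in X$.

An \emph{open castle} is a finite family $(S_i,B_i)_i$ of finite sets $S_i\subseteq G$ and open sets $B_i\subseteq X$ such that the levels $sB_i$, for $s\in S_i$, are pairwise disjoint. Its \emph{remainder} is the complement of the union of the levels.

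\begin{df}[\cite{Niu}]
The action has the \emph{uniform Rokhlin property} if for every finite set $K\subseteq G$ and every $\ep>0$ there is an open castle with $(K,\ep)$-invariant shapes $S_i$ whose remainder has $\ocap<\ep$.
\end{df}

Free actions on zero-dimensional compact metrizable spaces have this property \cite[Theorem~3.13]{KS}. By compactness, the sets $B_i$ may then be taken clopen.

\subsection{Signals}

Fix an enumeration $e=g_0,g_1,\dots$ of $G$.

\begin{df}\label{df:signal}
A \emph{signal} is a continuous map $F=(F^1,\dots,F^l)\colon X\to\R^l$, for some $l$. We set
\begin{align*}
\cost(F)&=\sup_{\mu\in M_G(X)}\sum_{i=1}^l\mu(F^i\neq0),\\
\rho_F(x,y)&=\max_{j\ge 0}\,2^{-j}\|F(g_jx)-F(g_jy)\|_\infty .
\end{align*}
A point $x$ is a \emph{$k$-loop} of $F$ if $\rho_F(kx,x)=0$.
\end{df}

The function $\rho_F$ is a continuous pseudometric. It can only increase when coordinates are added to $F$. The quotient of $X$ by $\rho_F=0$ is a factor of the action. The set $\Gamma_F(x)=\{g:\rho_F(gx,x)=0\}$ is the stabilizer of the image of $x$ in this factor.

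The next lemma uses the familiar device of cutting different coordinates at different thresholds; compare \cite{LW, Mey}.

\begin{lma}\label{gp}
Let $F$ be a signal and let $\eta>0$.
\begin{enumerate}
\item There is a finite open cover $(V_t)_t$ of $X$ by sets of $\rho_F$-diameter at most $\eta$ such that the function $m(x)=\#\{t:x\in\overline{V_t}\}$ satisfies
\[
\int\log_2m\,d\mu\le\cost(F)\qquad\text{for all }\mu\in M_G(X).
\]
\item There are pairwise disjoint closed sets $C_1,\dots,C_N$ of $\rho_F$-diameter at most $\eta$ with $\ocap(X\setminus\bigcup_tC_t)\le\cost(F)$.
\end{enumerate}
\end{lma}

\begin{proof}
Choose a finite set $D\subseteq G$ such that $\rho_F(x,y)\le\eta$ whenever $\|F(gx)-F(gy)\|_\infty\le\eta$ for all $g\in D$. For each $g\in D$, cover the values of all coordinates of $F$ by a finite family $\mathcal I_g$ of open intervals of length at most $\eta$, with no point in three of their closures. Let $Q_g$ be the set of points lying in two of the closures. We take the overlaps to be short intervals around distinct non-zero numbers. In this way the sets $Q_g$ are pairwise disjoint and do not contain $0$.

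Let $(V_t)_t$ consist of the sets $\bigcap_{g,i}\{x:F^i(gx)\in I_{g,i}\}$, with $I_{g,i}\in\mathcal I_g$. Then $\log_2m(x)$ is at most the number of pairs $(g,i)$ with $F^i(gx)\in Q_g$. By invariance of $\mu$,
\[
\int\log_2m\,d\mu\le\sum_i\sum_{g\in D}\mu(F^i\in Q_g)\le\sum_i\mu(F^i\ne0).
\]
For (2), take $C_t=\overline{V_t}\setminus\bigcup_{s\neq t}V_s$. These sets are pairwise disjoint, and they cover $\{m=1\}$.
\end{proof}

\subsection{Approximate stabilizers}

Let $E\subseteq G$ be a finite set, which will be fixed whenever this notation is used. For a signal $F$, a number $\eta>0$ and a point $x\in X$, define the subgroup
\[
\Lambda(F,\eta,x)=\big\langle g^{-1}g' : g,g'\in E,\ \rho_F(gx,g'x)\le\eta\big\rangle .
\]
It can only shrink when $\eta$ decreases or coordinates are added to $F$. As a function of $x$, it is Borel and takes finitely many values.

\begin{lma}\label{stab}
Given $F$, $E$ and $\beta>0$, the following holds for all sufficiently small $\eta>0$. If $x\in X$ and $g,g'\in E$ satisfy $g^{-1}g'\in\Lambda(F,\eta,x)$, then $\rho_F(gx,g'x)<\beta$.
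\end{lma}

\begin{proof}
Suppose that there are counterexamples $x_j$ for a sequence $\eta_j\to0$. Passing to a subsequence, we may assume that $x_j\to x$. We may also assume that neither the pair $(g,g')$ nor the set of pairs defining $\Lambda(F,\eta_j,x_j)$ depends on $j$. Then all generators of this group lie in $\Gamma_F(x)$, and hence so does $g^{-1}g'$. Thus $\rho_F(gx,g'x)=0$, whereas $\rho_F(gx,g'x)\ge\beta$ by continuity.
\end{proof}

\section{Random walks and chains of subgroups}\label{S3}

In this section and the next one, $G$ is an infinite Liouville group and $k\in G\setminus\{e\}$ is fixed. Let $S$ be a finite symmetric generating set containing $e$ and $k$, and write $B_R=S^R$.

Let $\nu$ be a measure as in the definition of a Liouville group. For large $l$, the measure $\frac12\delta_e+\frac1{2l}\sum_{j=1}^l\nu^{*j}$ charges every element of $S$. Its $n$-th convolution power is a mixture of the measures $\nu^{*j}$ with $j\le ln$. This power therefore has entropy at most $\log_2(ln+1)+H(\nu^{*ln})=o(n)$. So we may assume that
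\[
\nu(e)\ge\tfrac12\qquad\text{and}\qquad \nu(s)\ge a\quad\text{for all }s\in S,
\]
for some $a\in(0,\frac12]$.

We generate independent steps $\xi_1,\xi_2,\dots$ of law $\nu$ as follows. With probability $a$, a step is a \emph{toss}, and then it equals $e$ or $k$ with equal probability. Otherwise it is drawn from the complementary distribution. The sample space records which steps are tosses. Set $w_0=e$ and $w_j=\xi_j\cdots\xi_1$.

The following bound is standard. We include a proof to show that it is uniform in the subgroup.

\begin{lma}\label{heat}
There is a constant $C$, depending only on $a$, with the following property. If $\Lambda\le G$ has index at least $n$, then $\Prob(w_ju=v)\le Cj^{-1/2}$ for all $u,v\in G/\Lambda$ and $1\le j\le n$.
\end{lma}

\begin{proof}
The transition operator $P$ on $\ell^2(G/\Lambda)$ satisfies $0\le P\le1$. Put $\varphi=P^{2j}\delta_u$ and $q=\varphi(u)=\|P^j\delta_u\|^2$. Since $(1-t)t^{2j}\le1/(2j)$ on $[0,1]$, we have $\langle(1-P)\varphi,\varphi\rangle\le q/(2j)$.

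At most $2/q$ cosets satisfy $\varphi\ge q/2$. So either $q\le2/n$, or there is a simple $S$-path with at most $2/q$ edges from $u$ to a coset where $\varphi<q/2$. In the second case, the Cauchy--Schwarz inequality along the path gives
\[
\frac{q^2}4\le\frac2q\cdot\frac1a\cdot\frac q{2j}.
\]
Hence $q\le\max\{2/n,\,2(aj)^{-1/2}\}$ for every $u$. Finally, for $i\ge2j$, every matrix entry of $P^i$ is bounded by the supremum of the diagonal entries of $P^{2j}$.
\end{proof}

\begin{df}
Let $G=\Lambda_0\supseteq\Lambda_1\supseteq\dots\supseteq\Lambda_{N+1}$ be a chain of subgroups. An element $g\in G$ has \emph{level} $t\in\{0,\dots,N\}$ if $g^{-1}kg\in\Lambda_t\setminus\Lambda_{t+1}$. The walk \emph{hits} level $t$ at step $i$ if $w_{i-1}$ has level $t$ and step $i$ is a toss. We write $h_j$ for the number of distinct levels hit during the first $j$ steps.
\end{df}

The next estimate is the link between stabilizers and entropy. The subgroups need not be normal.

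\begin{prop}\label{walk}
For every chain as above, every $j\ge 1$ and every $g\in G$, we have
\begin{equation}\label{exp}
\E\big[2^{h_j}\,1_{\{w_j\in g\Lambda_{N+1}\}}\big]\le1 .
\end{equation}
Moreover, $\E[h_j]\le H(\nu^{*j})$.
\end{prop}

\begin{proof}
Let $h^{<t}$ be the number of levels smaller than $t$ which are hit during the first $j$ steps. Set $Z_t=\E[2^{h^{<t}}1_{\{w_j\in g\Lambda_t\}}]$. Then $Z_0=1$, and it suffices to show that $Z_{t+1}\le Z_t$.

Consider a path of length $j$ which hits level $t$, for the first time at step $i$. Change the outcome of the toss at step $i$. This leaves $w_0,\dots,w_{i-1}$ unchanged, so it defines a probability preserving involution on the set of such paths. It replaces $w_l$ by $w_l\lambda$ for all $l\ge i$, where
\[
\lambda=w_{i-1}^{-1}k^{\pm1}w_{i-1}\in\Lambda_t\setminus\Lambda_{t+1}.
\]
Conjugation by $\lambda$ preserves each of $\Lambda_0,\dots,\Lambda_t$. Hence the involution preserves $h^{<t}$ and the coset $w_j\Lambda_t$, while it changes the coset $w_j\Lambda_{t+1}$.

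So at most one path of each pair contributes to $Z_{t+1}$, and its weight there is doubled. If one does, then both contribute to $Z_t$. A path which does not hit level $t$ contributes at least as much to $Z_t$ as to $Z_{t+1}$. This proves \eqref{exp}.

In particular, $\E[2^{h_j}1_{\{w_j=g\}}]\le1$ for all $g$. Multiplying by $\nu^{*j}(g)$ and summing over $g$ gives $\E[2^{h_j}\nu^{*j}(w_j)]\le1$. Jensen's inequality now yields $\E[h_j]-H(\nu^{*j})\le0$.
\end{proof}

\section{Removing loops at small cost}\label{S4}

This section is devoted to Theorem~\ref{D}. Since $k$ has no fixed points, there is a continuous map $\psi\colon X\to\R^d$ with $\psi(kx)\ne\psi(x)$ for all $x\in X$. The numbers $d$ and $a$ are fixed from now on. For a signal $F$, we write
\[
\delta_F(x)=\rho_F(kx,x).
\]

\subsection{Enlarging a signal}

We would like to choose a loop near a given point and record $\psi$ there, but such a choice cannot be made continuously. The next lemma avoids this problem. The choice is allowed to fail only where an approximate loop is already a definite distance from being an exact one.

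\begin{lma}\label{step}
Let $F$ be a signal, let $\eta>0$, let $W\subseteq G$ be finite, and let $f\colon X\to[0,1]$ be continuous. There are a continuous function $P\ge0$ and a number $\beta>0$ such that the following hold for the signal $F'=(F,P,P\psi)$.
\begin{enumerate}
\item $\mu(P>0)\le\mu(f>0)$ for all $\mu\in M_G(X)$. If $W=\{e\}$, then $\{P>0\}\subseteq\{f>0\}\cap\{\delta_F<\eta\}$.
\item If $f(z)=1$ and $\delta_F(sz)<\eta$ for some $s\in W$, then there is $s'\in W$ with $\delta_F(s'z)<\eta$ and $\delta_{F'}(s'z)\ge\beta$.
\end{enumerate}
\end{lma}

\begin{proof}
Choose continuous functions $b,c\colon X\to[0,1]$ such that
\begin{align*}
c&=1\text{ on }\{\delta_F\le\eta/4\}, & c&=0\text{ on }\{\delta_F\ge\eta/2\},\\
b&=1\text{ on }\{\delta_F\le\eta/2\}, & b&=0\text{ on }\{\delta_F\ge\eta\}.
\end{align*}
Write $W=\{s_1,\dots,s_q\}$, and put
\[
p_i(z)=f(z)\,c(s_iz)\prod_{j<i}\big(1-b(s_jz)\big),\qquad P(y)=\sum_{i=1}^qp_i(s_i^{-1}y).
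\]
If $p_i(z)>0$, then $b(s_iz)=1$, and so $p_j(z)=0$ for all $j>i$. The sets $\{p_i>0\}$ are therefore disjoint subsets of $\{f>0\}$. Since $\{P>0\}=\bigcup_is_i\{p_i>0\}$, we obtain (1).

If $P(y)>0$, then the map $(P,P\psi)$ takes different values at $y$ and $ky$. Thus $\delta_{F'}$ does not vanish on the compact set $\{P\ge1\}\cup\{\delta_F\ge\eta/4\}$. Let $\beta>0$ be a lower bound for $\delta_{F'}$ on this set.

For $z$ as in (2), let $i$ be the least index with $\delta_F(s_iz)<\eta$. Then $p_i(z)=c(s_iz)$. So either $\delta_F(s_iz)\ge\eta/4$ or $P(s_iz)\ge1$. In both cases $s'=s_i$ works.
\end{proof}

\begin{prop}\label{pass}
Let $F_0$ be a signal, let $\eta_1>0$, let $E,W\subseteq G$ be finite, and let $f_1,\dots,f_N\colon X\to[0,1]$ be continuous. There are signals $F_t=(F_{t-1},P_t,P_t\psi)$ and numbers $\eta_1\ge\eta_2\ge\dots\ge\eta_{N+1}>0$ with the following properties. For $x\in X$, levels refer to the chain given by
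\[
\Lambda_0(x)=G,\qquad \Lambda_t(x)=\Lambda(F_{t-1},\eta_t,x)\quad(1\le t\le N+1).
\]
\begin{enumerate}
\item $\mu(P_t>0)\le\mu(f_t>0)$ for all $\mu\in M_G(X)$.
\item Suppose that $Wg\cup kWg\subseteq E$, that $f_t(gx)=1$, and that $\delta_{F_{t-1}}(sgx)<\eta_t$ for some $s\in W$. Then some element of $Wg$ has level $t$.
\item If $W=\{e\}$, then $\{P_t>0\}\subseteq\{f_t>0\}\cap\{\delta_{F_{t-1}}<\eta_t\}$, and $F_N$ has no $k$-loops in $\bigcup_t\{f_t=1\}$.
\end{enumerate}
\end{prop}

\begin{proof}
Given $F_{t-1}$ and $\eta_t$, apply Lemma~\ref{step} with $f=f_t$ to obtain $F_t$ and $\beta_t$. Then use Lemma~\ref{stab} for $F_t$ and $\beta_t$ to choose $\eta_{t+1}\le\eta_t$. Parts (1) and (3) follow directly from Lemma~\ref{step}.

In the situation of (2), Lemma~\ref{step} gives $g'\in Wg$ with $\delta_{F_{t-1}}(g'x)<\eta_t$ and $\delta_{F_t}(g'x)\ge\beta_t$. The first inequality shows that $g'^{-1}kg'\in\Lambda_t(x)$. The second one and the choice of $\eta_{t+1}$ show that $g'^{-1}kg'\notin\Lambda_{t+1}(x)$.
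\end{proof}

\subsection{Proof of Theorem~\ref{D}}

Fix $\ep\in(0,1)$. We construct a signal for which both the cost and the capacity of the loops are bounded by $\ep$ times a constant depending only on $a$ and $d$.

No choice below depends on a measure. In the estimates, $\mu\in M_G(X)$ is arbitrary, the point $x$ has law $\mu$, and the walk is independent of $x$. Note that the process $(w_jx,\xi_{j+1},\xi_{j+2},\dots)_{j\ge0}$ is stationary.

\medskip\noindent\emph{Step 1: the parameters.}
By the marker property, there are a continuous function $f\colon X\to[0,1]$, a closed set $Z\subseteq\{f=1\}$ and a number $R\ge1$ such that $\ocap(f>0)\le\ep$ and $B_Ry$ meets $Z$ for every $y\in X$. Fix a Borel map $\sigma\colon X\to B_R$ with $\sigma(y)y\in Z$.

Let $C$ be the constant from Lemma~\ref{heat}. Put $r=2R+1$ and $C_1=1+4C|B_{2R}|$. For $\tau\ge r$ and $T=\lfloor\tau/r\rfloor$, set
\[
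\Delta(\tau)=\tau^{-1}+(1+C_1)T^{-1/10}+\tau^2\big(1-a^r/2\big)^{T^{1/5}}.
\]
Choose a power of two $\tau_0\ge r$ such that $\sum_{i\ge0}\Delta(2^i\tau_0)<\ep$. By the Liouville property, there is $n\ge\tau_0$ with
\begin{equation}\label{liou}
\tau_0\,H(\nu^{*n})\le\ep n .
\end{equation}
Choose a finite set $E_0\ni e$ such that $\Prob(w_j\in E_0\text{ for all }j\le n)\ge1-\ep$.

We now use a second, much sparser marker. Fix a finite set $Q\subseteq G$ with $|Q|\ge n|B_R|/\ep$. There are a continuous function $F_0\colon X\to[0,1]$ and a finite set $L\subseteq G$ such that:
\begin{itemize}
\item the sets $q\{F_0>0\}$, for $q\in Q$, are pairwise disjoint;
\item $Lx$ meets $\{F_0=1\}$ for every $x\in X$.
\end{itemize}
Thus $\cost(F_0)\le\ep/(n|B_R|)$. Set $E=QL\cup B_rE_0$.

If $g\in L$ and $F_0(gx)=1$, then the points $qgx$, for $q\in Q$, are pairwise $\rho_{F_0}$-separated by a constant depending only on $Q$. By Lemma~\ref{stab}, there is $\eta_1>0$ such that
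\begin{equation}\label{index}
[G:\Lambda(F_0,\eta_1,x)]\ge|Q|\ge n\qquad\text{for all }x\in X.
\end{equation}

\medskip\noindent\emph{Step 2: the first enlargement.}
Lemma~\ref{gp} gives pairwise disjoint closed sets $C_1,\dots,C_N$ of $\rho_{F_0}$-diameter at most $\eta_1$ with
\[
\ocap\Big(X\setminus\bigcup_tC_t\Big)\le\frac{\ep}{n|B_R|}.
\]
Choose continuous functions $0\le f_t\le f$ with disjoint supports such that $f_t=1$ on $Z\cap C_t$. Apply Proposition~\ref{pass} with $W=B_R$, and write $F^*=F_N$ and $\eta^*=\eta_{N+1}$. By part (1) of that proposition,
\begin{equation}\label{cost1}
\cost(F^*)\le\cost(F_0)+(d+1)\ocap(f>0)\le(d+2)\ep .
\end{equation}
Let $D=\{\delta_{F^*}<\eta^*\}$ be the set of approximate loops which remain.

\medskip\noindent\emph{Step 3: walks starting in $D$ rarely return.}
We claim that
\begin{equation}\label{noreturn}
\Prob\big(x\in D\text{ and }\rho_{F^*}(w_jx,x)\le\eta^*\text{ for some }j\in[\tau_0,n]\big)\le3\ep .
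\end{equation}

Let $\mathcal G$ be the event that $w_j\in E_0$ for all $j\le n$, and that $B_Rw_jx\subseteq\bigcup_tC_t$ for all $j<n$. Then $\Prob(\mathcal G)\ge1-2\ep$. On $\mathcal G$, a return at time $j\le n$ as in \eqref{noreturn} implies that $w_j\in\Lambda_{N+1}(x)$. So it is enough to prove, for every power of two $\tau\in[\tau_0,n]$, that
\begin{equation}\label{dyadic}
\Prob\big(\mathcal G,\ x\in D,\ w_j\in\Lambda_{N+1}(x)\text{ for some }j\in[\tau,2\tau)\big)\le\Delta(\tau).
\end{equation}
Here and below, $h_j$ refers to the chain $(\Lambda_t(x))_t$.

For fixed $x$ and $j\ge\tau$, inequality \eqref{exp} gives
\[
\Prob\big(w_j\in\Lambda_{N+1}(x),\ h_\tau\ge2\log_2\tau\big)\le\tau^{-2}.
\]
Summing over $j\in[\tau,2\tau)$ accounts for the term $\tau^{-1}$ in $\Delta(\tau)$. It remains to bound the probability of the event $\mathcal G\cap\{x\in D\}\cap\{h_\tau<2\log_2\tau\}$.

Put $y_i=w_{ir}x$. Say that the index $i$ has \emph{colour} $t$ if $w_{ir}\in E_0$ and $\sigma(y_i)y_i\in C_t$. On $\mathcal G$, every index $0\le i<T$ has a colour. We make three estimates.

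(i) Let $\mathcal A_i$ be the event that $y_i\in D$ and that at most $T^{9/10}$ of the points $y_i,\dots,y_{i+T-1}$ lie in $D$. At most $T^{9/10}$ of the events $\mathcal A_0,\dots,\mathcal A_{T-1}$ can occur together, as one sees by looking at the first which occurs. By stationarity, $\Prob(\mathcal A_0)\le T^{-1/10}$.

(ii) Suppose that $i<i'<T$ have the same colour. Each $C_t$ has $\rho_{F_0}$-diameter at most $\eta_1$, and $B_RE_0\subseteq E$. Hence
\[
w_{i'r}\Lambda_1(x)\in B_{2R}\,w_{ir}\Lambda_1(x).
\]
By \eqref{index} and Lemma~\ref{heat}, this has probability at most $C|B_{2R}|(i'-i)^{-1/2}$. The expected number of ordered pairs of indices in $[0,T)$ with equal colours, diagonal included, is therefore at most $C_1T^{3/2}$. This number exceeds $T^{8/5}$ with probability at most $C_1T^{-1/10}$.

(iii) Call $i\in[0,T)$ a \emph{trial} if $y_i\in D$, the index $i$ has a colour, and no earlier trial has this colour. Whether $i$ is a trial depends only on $x$ and the first $ir$ steps.

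Let $i$ be a trial of colour $t$, and put $g=\sigma(y_i)w_{ir}$. Then $f_t(gx)=1$ and $y_i\in B_Rgx$. Moreover, $\delta_{F_{t-1}}(y_i)<\eta^*\le\eta_t$. By Proposition~\ref{pass}(2), some element of $B_Rg\subseteq B_{2R}w_{ir}$ has level $t$. With conditional probability at least $a^r$, the next $2R$ steps lead to this element and the step after them is a toss. In this case we call the trial \emph{successful}. Distinct trials have distinct colours, so $h_\tau$ is at least the number of successes.

Let $n_i$ and $s_i$ be the numbers of trials and of successes among the first $i$ indices. Then $2^{-s_i}(1-a^r/2)^{-n_i}$ is a supermartingale with initial value $1$. Therefore
\[
\Prob\big(n_T\ge T^{1/5},\ h_\tau<2\log_2\tau\big)\le\tau^2(1-a^r/2)^{T^{1/5}}.
\]

Now suppose that $\mathcal G$ holds, that $x\in D$, and that the exceptional events in (i) and (ii) do not occur. Then more than $T^{9/10}$ indices $i<T$ satisfy $y_i\in D$. By the Cauchy--Schwarz inequality, they carry at least $T^{9/5}/T^{8/5}=T^{1/5}$ distinct colours. Thus $n_T\ge T^{1/5}$, and (iii) applies. This proves \eqref{dyadic}, and hence \eqref{noreturn}.

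\medskip\noindent\emph{Step 4: the second enlargement.}
By Lemma~\ref{gp} and \eqref{cost1}, there are pairwise disjoint closed sets $C'_1,\dots,C'_{N'}$ of $\rho_{F^*}$-diameter at most $\eta^*$ such that
\[
Y=X\setminus\bigcup_tC'_t\qquad\text{satisfies}\qquad\ocap(Y)\le(d+2)\ep .
\]
Choose continuous functions $f'_t\colon X\to[0,1]$ with disjoint supports and $f'_t=1$ on $C'_t$. Apply Proposition~\ref{pass} to these functions, with initial signal $F^*$, initial tolerance $\eta^*$, the same set $E$, and $W=\{e\}$. Denote the new functions by $P'_t$ and the final signal by $F$. By part (3), all $k$-loops of $F$ lie in $Y$.

It remains to bound the cost of $F$. Set
\[
A=\bigcup_t\big(\{P'_t>0\}\cap C'_t\big).
\]
By part (3), we have $A\subseteq D$, and the sets $\{P'_t>0\}$ are pairwise disjoint subsets of $A\cup Y$. By parts (2) and (3), if $g\in E_0$ and $gx\in A\cap C'_t$, then $g$ has level $t$ for the new chain at $x$.

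Call a time $j\in[0,n)$ \emph{good} if
\begin{itemize}
\item $w_j\in E_0$, $w_jx\in A$, and step $j+1$ is a toss;
\item $\rho_{F^*}(w_{j'}x,w_jx)>\eta^*$ for all $j'\in[j+\tau_0,j+n]$.
\end{itemize}
By stationarity and \eqref{noreturn}, each $j$ is good with probability at least $a\mu(A)-4\ep$.

At a good time $j$, the walk hits the level $t$ determined by $w_jx\in C'_t$. Two good times with the same $t$ differ by less than $\tau_0$, because $C'_t$ has $\rho_{F^*}$-diameter at most $\eta^*$. So the number of good times is at most $\tau_0h_n$, where $h_n$ now refers to the new chain. Proposition~\ref{walk} and \eqref{liou} give
\[
n\big(a\mu(A)-4\ep\big)\le\tau_0\,\E[h_n]\le\tau_0H(\nu^{*n})\le\ep n .
\]
Hence $\ocap(A)\le5\ep/a$, and
\[
\cost(F)\le(d+2)\ep+(d+1)\big(5\ep/a+(d+2)\ep\big).
\]
Since $a$ and $d$ do not depend on $\ep$, the theorem follows. \qed

\section{From signals to Rokhlin towers}\label{S5}

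In this section $G$ is any countably infinite amenable group. We assume that the conclusion of Theorem~\ref{D} holds for all $k\neq e$.

\subsection{Colourings with a bounded number of colours}

A cheap signal with few loops gives a proper colouring of most of $X$, but with no control on the number of colours. One round of colour reduction \cite{CV, Linial} lowers this number, at the price of enlarging the set where the colour is ambiguous. We restore general position after each round. In this way the losses do not accumulate, however many rounds are needed.

\begin{prop}\label{colour}
For every non-empty finite symmetric set $K\subseteq G\setminus\{e\}$ there is $M\in\mathbb N$ with the following property. For every $\ep>0$ there are pairwise disjoint open sets $O_1,\dots,O_M\subseteq X$ such that $O_c\cap kO_c=\emptyset$ for all $c$ and all $k\in K$, and $\ocap(X\setminus\bigcup_cO_c)<\ep$.
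\end{prop}

\begin{proof}
Logarithms in this proof are natural, and $q=|K|$. By Chebyshev's estimate, there is an absolute constant $C_0$ such that every integer $b\ge1$ has a prime non-divisor $p\le C_0(1+\log b)$. Choose an integer $M_0$ with $1+\log M_0\ge4(q+1)$ and
\begin{equation}\label{M0}
\log(2C_0^2)+2\log(2q)+2\log(1+\log M_0)\le\log M_0 .
\end{equation}
We show that $M=3M_0$ works. Put $\Psi(c)=\max\{0,\log(c/M_0)\}$.

Let $\delta>0$. By concatenating signals, we find a signal $F$ of cost less than $\delta$ such that the union over $k\in K$ of its sets of $k$-loops has $\ocap<\delta$. Passing to the factor defined by $F$, we may assume that $\rho_F$ is a compatible metric on $X$. There is then a closed set $Z$ with $\ocap(X\setminus Z)<\delta$ on which no element of $K$ has a fixed point.

By a \emph{colouring} we mean a family $(V_c)_{c\ge1}$ of open sets, all but finitely many empty, which covers $Z$ and satisfies $V_c\cap kV_c=\emptyset$ for all $k\in K$. Colourings exist by compactness. The function $\varphi(x)=\min\{c:x\in V_c\}$ is upper semicontinuous on $Z$. The \emph{weight} of the colouring is
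\[
I=\sup_\mu\int_Z\Psi(\varphi)\,d\mu .
\]

\emph{General position.} Take a colouring of weight $I$. By \eqref{dini}, there is a continuous function $h>\Psi(\varphi)1_Z$ with $\int h\,d\mu\le I+\delta$ for all $\mu$. The open sets $V_c\cap\{h>\Psi(c)\}$ cover $Z$.

Take a cover as in Lemma~\ref{gp}(1), with multiplicity function $m$. We choose it so fine that the closure of each member meeting $Z$ lies in one of these open sets. Discard the other members, and merge the remaining ones according to $c$. This gives open sets $W_c$ which cover $Z$ and satisfy $\overline{W_c}\subseteq V_c\cap\{h>\Psi(c)\}$. The list $L(x)=\{c:x\in\overline{W_c}\}$ has at most $m(x)$ elements, and each of them is at most $M_0e^{h(x)}$.

\emph{Reduction.} Put
\[
N(x)=\bigcup_{k\in K}L(kx),\qquad \tilde h(x)=h(x)+\sum_{k\in K}h(kx).
\]
Note that $L(x)\cap N(x)=\emptyset$. For a prime $p$ and $0\le i<p$, let $V'_{p^2+i}$ be the set of points $x$ such that
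\begin{itemize}
\item $x\in W_c$ for some $c\equiv i \pmod p$;
\item no element of $N(x)$ is congruent to $i$ modulo $p$.
\end{itemize}
The indices $p^2+i$ are distinct, and we leave $V'_c$ empty for all other $c$. These sets are open, because $N(x')\subseteq N(x)$ for all $x'$ near $x$. By the two defining conditions, none of them contains both $x$ and $kx$ for any $k\in K$.

Let $x\in Z$, say $x\in W_c$. The positive integer $\prod_{c'\in N(x)}|c-c'|$ is at most $(M_0e^{\tilde h(x)})^{|N(x)|}$. So it has a prime non-divisor
\[
p\le C_0\big(1+|N(x)|\big)\big(1+\log M_0+\tilde h(x)\big).
\]
Then $x\in V'_{c''}$ for some $c''\le2p^2$. This bound on $p$ is uniformly bounded in $x$, so we may discard all larger primes. We obtain a new colouring, with least colour function $\varphi'$.

We have $1+|N(x)|\le2q\prod_{k\in K}m(kx)$, and
\[
\log(1+\log M_0+\tilde h)\le\log(1+\log M_0)+\frac{\tilde h}{4(q+1)} .
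\]
Together with \eqref{M0}, this gives
\[
\Psi(\varphi'(x))\le2\sum_{k\in K}\log m(kx)+\frac{\tilde h(x)}{2(q+1)}\qquad(x\in Z).
\]
Integrating, we see that the new weight is at most $2q\delta+(I+\delta)/2$.

After finitely many rounds we reach a colouring of weight at most $(4q+3)\delta$. Apply the general position step to it once more, and set
\[
O_c=W_c\setminus\bigcup_{c'\ne c}\overline{W_{c'}}\qquad(c\le 3M_0).
\]
These sets cover $Z\cap\{m=1\}\cap\{h\le1\}$. The complement of their union therefore has $\ocap\le(4q+6)\delta$. Take $\delta$ small, and pull the sets back to the original space.
\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem~\ref{E}]
Let $(K_n)_n$ be an increasing sequence of non-empty finite symmetric sets with union $G\setminus\{e\}$. Let $M_n$ be the number given by Proposition~\ref{colour} for $K_n$. Let $\Omega_n$ be the space of maps $\omega_n\colon G\to\{1,\dots,M_n+|K_n|+1\}$ such that $\omega_n(kg)\neq\omega_n(g)$ for all $k\in K_n$ and $g\in G$. It carries the action $(h\omega_n)(g)=\omega_n(gh)$. The product $\Omega=\prod_n\Omega_n$ is a free, zero-dimensional, compact metrizable $G$-space.

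Fix a finite set $K\subseteq G$ and $\ep>0$. Choose a clopen castle $(S_i,B_i)_i$ in $\Omega$ with $(K,\ep)$-invariant shapes, whose remainder has $\ocap<\ep/2$. Put $\Sigma=\bigcup_iS_i$. There are $n_0$ and a finite set $D\subseteq G$ such that membership in each $B_i$ depends only on the restrictions $\omega_n|_D$ with $n\le n_0$.

For $n\le n_0$, choose sets $O^n_1,\dots,O^n_{M_n}\subseteq X$ as in Proposition~\ref{colour}. We may make their unions so large that the open set
\[
X_0=\bigcap_{n\le n_0}\ \bigcap_{g\in D}g^{-1}\Big(\bigcup_cO_c^n\Big)
\]
satisfies $\ocap(X\setminus X_0)<\ep/(2|\Sigma|)$. This is possible because the numbers $M_n$, and hence $\Omega$ and its castle, were fixed beforehand.

Let $J\subseteq X\times\Omega$ consist of the pairs $(x,\omega)$ such that $\omega_n(g)=c$ whenever $n\le n_0$ and $gx\in O^n_c$. The set $J$ is closed and invariant. It projects onto $X$, since the uncoloured elements of $G$ can be coloured greedily with the $|K_n|+1$ spare colours.

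For $x\in X_0$ and $(x,\omega)\in J$, the restrictions $\omega_n|_D$ with $n\le n_0$ are locally constant functions of $x$. Hence the sets
\[
B_i'=\{x\in X_0:\ \omega\in B_i\text{ whenever }(x,\omega)\in J\}
\]
are open. If $(x,\omega)\in J$ and $x\in sB'_i$, then $\omega\in sB_i$. It follows that $(S_i,B'_i)_i$ is an open castle in $X$.

Conversely, suppose that $(x,\omega)\in J$, that $\Sigma^{-1}x\subseteq X_0$, and that $\omega\in sB_i$ with $s\in S_i$. Then $x\in sB'_i$. Every $\mu\in M_G(X)$ lifts to an invariant measure on $J$. So the remainder of the new castle has
\[
\ocap\le \ocap\Big(\Omega\setminus\bigcup_iS_iB_i\Big)+|\Sigma|\ocap(X\setminus X_0)<\ep.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{B}]
Since the action is free, Theorem~\ref{D} applies to every $k\ne e$. The conclusion follows from Theorem~\ref{E}. In a free minimal action, every sufficiently small non-empty open set is a marker, which gives the last assertion.
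\end{proof}

\begin{proof}[Proof of Corollary~\ref{C}]
By \cite[Theorem~9.2]{Mey}, mean dimension and dynamical dimension agree for actions with the uniform Rokhlin property. So (1) follows from Theorem~\ref{B}.

For (2), the small boundary property implies mean dimension zero by \cite{LW}. Conversely, suppose that the mean dimension is zero. By (1), the dynamical dimension vanishes. This means that there are arbitrarily fine finite open covers whose multiplicity, minus one, has arbitrarily small integral against all invariant measures.

Take a shrinking $(W_i)_i$ of such a cover, and consider the sets $W_i\setminus\bigcup_{j\ne i}\overline{W_j}$. These are pairwise disjoint open sets of small diameter, and the complement of their union has small capacity. The existence of such families characterizes the small boundary property \cite[Theorem~5.5]{KS}. Finally, crossed products of free minimal actions with the small boundary property have uniform property $\Gamma$ \cite[Theorem~9.4]{KS}.
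\end{proof}

\begin{thebibliography}{99}

\bibitem{AAMV} G. Amir, O. Angel, N. Matte Bon and B. Vir\'ag, \emph{The Liouville property for groups acting on rooted trees}, Ann. Inst. Henri Poincar\'e Probab. Stat. 52 (2016).

\bibitem{CV} R. Cole and U. Vishkin, \emph{Deterministic coin tossing with applications to optimal parallel list ranking}, Inform. and Control 70 (1986).

\bibitem{Ers} A. Erschler, \emph{Liouville property for groups and manifolds}, Invent. Math. 155 (2004).

\bibitem{GLT} Y. Gutman, E. Lindenstrauss and M. Tsukamoto, \emph{Mean dimension of $\mathbb Z^k$-actions}, Geom. Funct. Anal. 26 (2016).

\bibitem{GL} Y. Gutman and C. Liu, \emph{Generic sharp shift embedding for amenable group actions with the uniform Rokhlin property and comparison}, arXiv:2609.31735.

\bibitem{Jos} M. Joseph, \emph{Amenable wreath products with non almost finite actions of mean dimension zero}, Trans. Amer. Math. Soc. 377 (2024).

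\bibitem{Kai} V. A. Kaimanovich, \emph{Poisson boundaries of random walks on discrete solvable groups}, in: Probability Measures on Groups X, Plenum, 1991.

\bibitem{KV} V. A. Kaimanovich and A. M. Vershik, \emph{Random walks on discrete groups: boundary and entropy}, Ann. Probab. 11 (1983).

\bibitem{KS} D. Kerr and G. Szab\'o, \emph{Almost finiteness and the small boundary property}, Comm. Math. Phys. 374 (2020).

\bibitem{Lin} E. Lindenstrauss, \emph{Mean dimension, small entropy factors and an embedding theorem}, Publ. Math. IH\'ES 89 (1999).

\bibitem{LW} E. Lindenstrauss and B. Weiss, \emph{Mean topological dimension}, Israel J. Math. 115 (2000).

\bibitem{Linial} N. Linial, \emph{Locality in distributed graph algorithms}, SIAM J. Comput. 21 (1992).

\bibitem{MB} N. Matte Bon, \emph{Topological full groups of minimal subshifts with subgroups of intermediate growth}, J. Mod. Dyn. 9 (2015), and \emph{Subshifts with slow complexity and simple groups with the Liouville property}, Geom. Funct. Anal. 24 (2014).

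\bibitem{Mey} T. Meyerovitch, \emph{A new notion of dimension for dynamical systems and shift embeddability}, arXiv:2601.13161.

\bibitem{Nar} P. Naryshkin, \emph{URP, comparison, mean dimension, and sharp shift embeddability}, arXiv:2410.01757.

\bibitem{Niu} Z. Niu, \emph{Comparison radius and mean topological dimension: Rokhlin property, comparison of open sets, and subhomogeneous $C^*$-algebras}, J. Anal. Math. 146 (2022).

\bibitem{NiuZd} Z. Niu, \emph{Comparison radius and mean topological dimension: $\mathbb Z^d$-actions}, Canad. J. Math. 76 (2024).

\bibitem{Ros} J. Rosenblatt, \emph{Ergodic and mixing random walks on locally compact groups}, Math. Ann. 257 (1981).

\bibitem{Shi} R. Shi, \emph{Finite mean dimension and marker property}, Trans. Amer. Math. Soc. 376 (2023).

\end{thebibliography}

\end{document}
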